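\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{The Tracy--Widom fluctuations of KPP fronts\\ in a space-time random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the KPP equation on the line when the growth rate is perturbed by a space-time white noise of fixed strength. Whenever the spreading speed is positive, we prove that the front fluctuates on the scale $t^{1/3}$, as predicted by Tripathy, Rocco, Casademunt and van Saarloos, and we identify the limit. For compactly supported data it is the Tracy--Widom GSE law. More generally, the three classes of data for which Bramson's logarithmic delay has the coefficients $0$, $1/2$ and $3/2$ lead to the GOE, GUE and GSE laws, respectively.
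\end{abstract}

\section{Introduction}

This paper concerns the non-negative solutions of
\begin{equation}\label{kpp}
\left\{\begin{array}{l}
u_t=\frac12u_{xx}+f(u)+\sigma\,\xi(t,x)\,u,\qquad t>0,\ x\in\R,\\[3pt]
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
where $\xi$ is a space-time white noise, $\sigma>0$, and the equation is understood in the It\^o sense. The function $f$ is locally Lipschitz on $[0,+\infty)$, and there are $r,K,\alpha>0$ such that
\begin{equation}\label{hypf}
f(z)\le rz\ \hbox{ for }z\ge0,\qquad f(z)\ge rz-Kz^{1+\alpha}\ \hbox{ for }0\le z\le1,\qquad \sup f<+\infty.
\end{equation}
The basic example is $f(u)=ru-u^2$, a logistic population with the random growth rate $r+\sigma\xi$. The almost sure growth rate of the linearized equation is
\[
\rho=r-\frac{\sigma^4}{24}.
\]
We assume that $\rho>0$, which is necessary for spreading at a positive speed, and put no other restriction on $\sigma$. Set $\lambda^*=\sqrt{2\rho}$. The initial datum is continuous, not identically zero, and for some $\nu,C>0$,
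\begin{equation}\label{hypu}
0\le u_0(x)\le Ce^{-\nu|x|};\qquad\hbox{if $\nu\le\lambda^*$, also }\ u_0(x)\ge C^{-1}e^{-\nu x}\ \hbox{ for large }x>0.
\end{equation}
Compactly supported data belong to the case $\nu>\lambda^*$. We define
\[
\lambda=\min(\nu,\lambda^*),\qquad c=\frac\lambda2+\frac\rho\lambda,\qquad
\beta=\left\{\begin{array}{ll}1&\hbox{if }\nu<\lambda^*,\\ 2&\hbox{if }\nu=\lambda^*,\\ 4&\hbox{if }\nu>\lambda^*.\end{array}\right.
\]
Our goal is to locate the front $X_\theta(t)=\sup\{x\in\R:\ u(t,x)\ge\theta\}$, where $\theta>0$ is a fixed level.

\subsubsection*{Results in homogeneous and periodic media}

For $\sigma=0$ and the classical KPP nonlinearities, the answer is due to Bramson~\cite{Br}. In the above notation his three cases read
\begin{equation}\label{bramson}
X_\theta(t)=ct-\frac{\beta-1}{2\lambda}\log t+O(1).
\end{equation}
Hamel, Nolen, Roquejoffre and Ryzhik gave a PDE proof for compactly supported data~\cite{HNRR1}, and showed that the coefficient $3/2$ persists in periodic media~\cite{HNRR2}. Their method is to replace the nonlinearity by a Dirichlet condition on a moving boundary, an idea related to G\"artner's killing of branching particles~\cite{Ga}. It is the starting point of the present work.

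\subsubsection*{Fronts in random media}

The existence of a spreading speed is known in many random media; see for instance~\cite{GF,NX}. Finer results are available when the medium depends on one variable only. If it depends on $x$, the front has Gaussian fluctuations of size $t^{1/2}$~\cite{No,CD,DS}, and stays within $O(\log t)$ of the front of the linearized equation~\cite{CD,DS}, under suitable mixing and velocity conditions. A similar picture holds for branching random walks in a medium that depends on $t$ alone~\cite{MM}. The demographic noise $\sqrt{u(1-u)}\,\xi$ dominates at small densities and leads to a different theory~\cite{MMQ}.

When the growth rate depends on both variables, a different behavior is expected. Rocco, Ebert and van Saarloos~\cite{RES} argued that the front is subdiffusive. Tripathy, Rocco, Casademunt and van Saarloos~\cite{TRCS} observed that the logarithm of the leading edge solves the Kardar--Parisi--Zhang (KPZ) equation, and predicted that the front inherits the KPZ exponents. On the line, this means fluctuations of size $t^{1/3}$. To our knowledge, this prediction has not been proved, and the limit laws have not been identified.

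\subsubsection*{The main results}

We first fix the normalization of the Tracy--Widom laws, following~\cite{BR}. Let $q$ solve $q''=xq+2q^3$ with $q\sim{\rm Ai}$ at $+\infty$, let $I(\eta)=\frac12\int_\eta^\infty q$, and set
\[
F_{\rm GUE}(\eta)=\exp\Big(-\int_\eta^\infty(x-\eta)q^2(x)\,dx\Big),\qquad
F_{\rm GOE}=F_{\rm GUE}^{1/2}\,e^{-I},\qquad F_{\rm GSE}=F_{\rm GUE}^{1/2}\cosh I.
\]
We write $F_1(\eta)=F_{\rm GOE}(2^{2/3}\eta)$, $F_2=F_{\rm GUE}$ and $F_4=F_{\rm GSE}$.

\begin{thm}\label{main}
Assume (\ref{hypf}), (\ref{hypu}) and $\rho>0$. For $\eta\in\R$, let
\[
x_\eta(t)=ct+\frac{\eta}{\lambda}\Big(\frac{\sigma^4t}{2}\Big)^{1/3}.
\]
Then, for every $\theta>0$,
\begin{equation}\label{law}
\lim_{t\to+\infty}\Pm\big(X_\theta(t)\le x_\eta(t)\big)=F_\beta(\eta).
\end{equation}
Moreover,
\begin{equation}\label{profile}
\lim_{\theta\to0}\,\limsup_{t\to+\infty}\Big|\Pm\big(u(t,x_\eta(t))\ge\theta\big)-\big(1-F_\beta(\eta)\big)\Big|=0.
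\end{equation}
\end{thm}

Property (\ref{profile}) shows that $X_\theta$ is a true front and not an isolated peak: at a given point of the window of size $t^{1/3}$, the solution is of order one as soon as the front has passed.

Our second result compares solutions driven by the same noise. It shows that the medium alone decides where the front is, and it gives the analog of the logarithmic delay.

\begin{thm}\label{delay}
(i) Let $\hat X_{\hat\theta}$ be the front for another nonlinearity and another initial datum satisfying the assumptions of Theorem~\ref{main}, with the same noise and the same $\sigma,r,\lambda,\beta$. Then, for all $\theta,\hat\theta>0$, we have $t^{-1/3}(X_\theta(t)-\hat X_{\hat\theta}(t))\to0$ in probability.

(ii) Let $\beta=4$, and let $\bar X_\theta$ be the front of the linearized equation, in which $f(u)$ is replaced by $ru$. Then $\Pm(\bar X_\theta(t)\le x_\eta(t))\to F_{\rm GUE}(\eta)$. The rescaled delay
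\[
\lambda\,(\sigma^4t/2)^{-1/3}\big(\bar X_\theta(t)-X_\theta(t)\big)
\]
is non-negative and tight as $t\to+\infty$. The mean of each of its limit laws is the difference of the means of $F_{\rm GUE}$ and $F_{\rm GSE}$, which is about $1.49$.
\end{thm}

Thus, in contrast with a medium that depends on $x$ alone, the linearized equation does not give the correct fluctuations.

Here is the reason for the GSE law. Take $\sigma=1$ and $\beta=4$, so that $c=\lambda$. The function $U(t,y)=e^{\lambda y}u(t,ct+y)$ solves the stochastic heat equation wherever $u$ is small. For that equation, $\log U$ is of size $t^{1/3}$, and it decorrelates over distances $t^{2/3}$. The nonlinearity imposes roughly that $\log U\le\lambda y$. It therefore acts as an absorbing wall, whose position is random and depends on the solution. But this wall stays within about $t^{1/3}$ of the origin, so on the scale $t^{2/3}$ it is straight. We trap $U$ between the solutions of two Dirichlet problems, with walls at distances slightly larger than $t^{1/3}$ on either side of the origin, and show that the two bounds have the same limit law. For the heat equation, a Dirichlet condition changes $t^{-1/2}$ into $t^{-3/2}$. For the stochastic heat equation, it changes GUE into GSE.

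\subsubsection*{Connection to directed polymers}

The solution of the linear Dirichlet problem is the partition function of a directed polymer above a hard wall. The GSE law was found in this geometry by Baik and Rains~\cite{BR} for last passage percolation, and was predicted for the continuum polymer by Gueudr\'e and Le Doussal~\cite{GLD}. The distributional input of our proof comes from the theory of exactly solvable polymers~\cite{ACQ,BW,CG,IMS,Pa,QS,Vi,Wu}; the statements we use are (\ref{tails}) and (a)--(e) in Section~\ref{sec:laws}. Our contribution is the passage from these linear problems to the nonlinear front. We do not treat media with a positive correlation length, or a noise coefficient that is nonlinear in $u$.

The paper has the following structure. Section~\ref{sec:lin} collects the properties of the linearized problem. The lower and upper bounds in Theorem~\ref{main} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}, up to auxiliary statements that are established in Sections~\ref{sec:est}--\ref{sec:laws}. Theorem~\ref{delay} is proved in Section~\ref{sec:delay}.

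\section{The linearized Dirichlet problem}\label{sec:lin}

The change of variables $(t,x)\mapsto(\sigma^4t,\sigma^2x)$ reduces the problem to $\sigma=1$, which we assume from now on. The noise is defined for all $t\in\R$, and $\F_s$ is the $\sigma$-field it generates up to time $s$. We put $g(z)=f(z)-z/24$, so that
\begin{equation}\label{g}
g(z)\le\rho z\ \hbox{ for }z\ge0,\qquad g(z)\ge(\rho-Kz^\alpha)z\ \hbox{ for }0\le z\le1.
\end{equation}

\subsubsection*{The Green function}

Let $p_t$ be the heat kernel of $\frac12\partial_x^2$, and let $Z(s,x;t,y)$, $s<t$, be the Green function of
\[
z_t=\tfrac12z_{yy}+\big(\tfrac1{24}+\xi\big)z,
\]
with the source at $(s,x)$. A function written in place of $x$ or $y$ is integrated against $Z$. For instance, $Z(s,\phi;t,y)=\int\phi(x)Z(s,x;t,y)\,dx$. The constant function one is denoted by $\one$.

We use the version of $Z$ constructed in~\cite{AJRS}. Almost surely, it is positive and continuous, satisfies the Chapman--Kolmogorov identity, and $Z(s,x;t,y)/p_{t-s}(y-x)$ grows at most polynomially in $(x,y)$, uniformly for bounded $s,t$. Moreover, for all endpoints there is a Markov bridge with kernel $Z$. This is a probability measure $Q=Q^{s,x;t,y}$ on continuous paths $\gamma$ from $(s,x)$ to $(t,y)$, called the polymer measure.

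The function $Z(s,\cdot;t,\cdot)$ depends only on the noise between the times $s$ and $t$. The law of $Z$ is invariant under translations and time reversal. For $w\in\R$,
\begin{equation}\label{shear}
Z(s,x+ws;t,y+wt)=e^{-w(y-x)-w^2(t-s)/2}\,Z_w(s,x;t,y),
\end{equation}
where $Z_w$ is the Green function for the white noise $\xi(t,y+wt)$. The usual moment bounds and Kolmogorov's criterion give
\begin{equation}\label{sup}
\E\sup_{1\le t\le2,\ y\in\R}e^{|y|}Z(0,0;t,y)+\E\sup_{0<t\le2,\ |y|\le1}Z(0,\one;t,y)<+\infty.
\end{equation}
We also need a weak form of the tail estimates of Corwin and Ghosal~\cite{CG}:
\begin{equation}\label{tails}
\Pm\big(|\log Z(0,0;t,0)|\ge at^{1/3}\big)\le Ce^{-a}\quad\hbox{for all }t\ge1,\ a\ge0.
\end{equation}

For a Borel set $A$ of paths, let $Z(s,x;t,y\,|A)=Z(s,x;t,y)\,Q(A)$. It has the Wiener chaos expansion
\begin{equation}\label{chaos}
Z(s,x;t,y\,|A)=e^{(t-s)/24}p_{t-s}(y-x)\sum_{k\ge0}\int_{s<t_1<\dots<t_k<t}\int_{\R^k}\pi_k^A\ \prod_{i=1}^k\xi(dt_i\,dx_i).
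\end{equation}
Here $\pi_k^A$ is the density of $(\gamma(t_1),\dots,\gamma(t_k))$ on the event $A$ for the Brownian bridge, and $\pi_0^A$ is the bridge probability of $A$. Indeed, for cylinder sets one multiplies the chaos expansions of $Z$ on consecutive time intervals, and the general case follows by a monotone class argument.

If $A$ is the set of paths whose graph lies in a closed set $D\subset\R^2$, we write $Z^D$ instead. This kernel satisfies the Chapman--Kolmogorov identity, and by (\ref{chaos}) it depends only on the noise in $D$. For $D=\{y\ge0\}$ we write $Z^+$. By (\ref{chaos}) again, $Z^+$ is the Green function of the Dirichlet problem on the half-line, and $\E Z^+(0,x;t,y)=e^{t/24}p_t^+(x,y)$, where
\begin{equation}\label{pplus}
p_t^+(x,y)=p_t(x-y)\big(1-e^{-2xy/t}\big)=2p_t(x)\,e^{-y^2/(2t)}\sinh(xy/t).
\end{equation}

\subsubsection*{The limit laws and two growth estimates}

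The next two statements are proved in Section~\ref{sec:laws}.

\begin{lem}\label{bdry}
Let $\phi\ge0$ have at most polynomial growth. The limit
\[
\partial Z^+(s,\phi;t)=\lim_{y\downarrow0}\,y^{-1}Z^+(s,\phi;t,y)
\]
exists in $L^2$. If $t-s\le1$ and $Y$ is either $\partial Z^+(s,\phi;t)$ or $Z^+(s,\phi;t,y)$ with $y>0$, then ${\rm Var}\,Y\le C(t-s)^{1/2}(\E Y)^2$, with an absolute constant $C$.
\end{lem}

The notation $\partial Z^D$ has the same meaning for a translated half-plane $D=\{y\ge b\}$. Let $B$ be a standard Brownian motion independent of $\xi$. Set $\phi_2=\one$, $\phi_4(x)=e^{B(x)-x}\one_{x\ge0}$, and
\[
G_1(t)=Z(0,\one;t,0),\qquad G_2(t)=\partial Z^+(0,\phi_2;t),\qquad G_4(t)=\partial Z^+(0,\phi_4;t).
\]

\begin{prop}\label{laws}
For $\beta\in\{1,2,4\}$, the variable $(t/2)^{-1/3}\log G_\beta(t)$ converges in law to $F_\beta$.
\end{prop}

Fix $\eps=1/200$. An event depending on a large parameter $R$ is called \emph{overwhelming} if its complement has probability $O(R^{-N})$ for every $N$. The following bounds are proved in Section~\ref{sec:est}.

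\begin{lem}\label{up}
With overwhelming probability, $Z(0,\one;t,y)\le\exp\big(R^{1/3+\eps}+|y|/R\big)$ for all $0<t\le R$ and all $y\in\R$.
\end{lem}

\begin{lem}\label{tube}
Let $D=\{|y|\le R^{1/4}\}$. For each $x,y\in[0,1]$, we have $Z^D(0,x;R,y)\ge\exp(-R^{7/8})$ with overwhelming probability, uniformly in $x,y$.
\end{lem}

By (\ref{shear}), it follows that for any $x,y\in\R$, with overwhelming probability,
\begin{equation}\label{tube2}
Z^D(0,x;R,y)\ge\exp\Big(-\frac{(y-x)^2}{2R}-R^{7/8}\Big),
\end{equation}
provided that $D$ contains all points within spatial distance $R^{1/4}$ of the segment from $(0,x)$ to $(R,y)$.

We will often use the following consequence of Markov's inequality, which we call \emph{averaging}. Let $Y(x)\ge0$ be a random function with $\Pm(Y(x)<k)\le\epsilon$ for every $x$, and let $\mu$ be a finite measure, of mass $|\mu|$, that is independent of $Y$. Then, with probability at least $1-2\epsilon$,
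\[
\mu\{Y\ge k\}\ge\tfrac12|\mu|,\qquad\hbox{and hence}\qquad\int Y\,d\mu\ge\tfrac12k|\mu|.
\]

\subsubsection*{The nonlinear solution in the moving frame}

If $f(z)$ is replaced by $f(\min(z,n))$, problem (\ref{kpp}) has a unique continuous non-negative mild solution~\cite{Sh}. By the stochastic Fubini theorem and the Chapman--Kolmogorov identity, it satisfies almost surely, for all $0\le s<t$ and $k,y\in\R$, the Duhamel formula
\begin{equation}\label{duh}
u(t,y)=e^{-k(t-s)}Z(s,u(s);t,y)+\int_s^te^{-k(t-t')}Z\big(t',g(u(t'))+ku(t');t,y\big)\,dt'.
\end{equation}
Taking $k=-\rho$ gives $u(t,y)\le e^{\rho t}Z(0,u_0;t,y)$. The right side is almost surely bounded on bounded time intervals and tends to zero as $|y|\to\infty$. So the truncation can be removed, and these properties hold for the solution of (\ref{kpp}). Taking expectations in the mild form of (\ref{kpp}) gives
\begin{equation}\label{mean}
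\E u(t,x)\le\|u_0\|_\infty+t\sup f.
\end{equation}

Let $v=c-\lambda$. Then $\lambda v=\rho-\lambda^2/2$, so that $v>0$ if $\beta=1$, and $v=0$ otherwise. Define
\[
U(t,y)=e^{\lambda(y-vt)}u(t,y+\lambda t),\qquad U_0=U(0,\cdot),\qquad \Z=Z_\lambda.
\]
The kernel $\Z$ has the same law as $Z$. Iterating (\ref{duh}) and using (\ref{shear}), we get the Feynman--Kac formula
\begin{equation}\label{FK}
U(t,y)=\int U(s,x)\,\Z(s,x;t,y)\,Q\Big[\exp\Big(-\int_s^tV(t',\gamma(t'))\,dt'\Big)\Big]dx.
\end{equation}
Here $Q$ is the polymer measure of $\Z$, and $V=\rho-g(u)/u\ge0$ is written in the moving frame. Since $U_0$ is bounded,
\begin{equation}\label{lin}
U(t,y)\le\Z(s,U(s);t,y)\le C\Z(0,\one;t,y).
\end{equation}

We will locate the front at a large time $T$, using the scales
\[
m=T^{1/3-\eps},\qquad L=T^{1/3+2\eps},\qquad \tau=T^{1/3+5\eps},\qquad \ell=\tau^{1/4},\qquad \delta=1/\log T.
\]
They satisfy $L^2/\tau=m$ and $\tau^{9/10}+\ell^2/\delta\le m$ for large $T$. Factors $e^{Cm}$ are thus negligible, while $L$ dominates the exponent in Lemma~\ref{up} with $R=T$. We write \emph{w.h.p.} for ``with probability tending to one as $T\to+\infty$''. When such a statement is made for each value of a parameter, the convergence is uniform in that parameter.

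Two simple facts will be used in both halves of the proof. First, by Lemma~\ref{bdry}, over a time step of length $\delta$ the variables $Z^+$ and $\partial Z^+$ are w.h.p.\ within a factor two of their conditional means. By (\ref{pplus}), we have $p_\delta^+(x,y)\ge ye^{-y^2/(2\delta)}\partial_yp_\delta^+(x,0)$, and $\partial_yp^+_\delta(x,0)\ge2e^{-\ell^2/\delta}$ for $x\in[\ell,\ell+1]$. Hence, if $t-s\ge1$, $y\in[1,2]$, and $\phi\ge0$ is bounded and independent of $\xi$, then w.h.p.
\begin{eqnarray}
Z^+(s,\phi;t,y)&\ge&T^{-3}\,\partial Z^+(s,\phi;t),\label{S1}\\
\partial Z^+(s,\phi;t+\delta)&\ge&e^{-m}\,Z^+(s,\phi;t,\one_{[\ell,\ell+1]}).\label{S2}
\end{eqnarray}

Second, given $S\le T$, let $n=\lceil T^2\rceil$ and $s_j=jS/n$. Let $\mathcal O$ be the set of paths that move by more than $L/2$ during one of the intervals $[s_j,s_{j+1}]$, $0\le j<n$. By (\ref{chaos}), for large $T$,
\begin{equation}\label{osc}
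\E\,Z(0,\one;S,y\,|\mathcal O)\le Cn\,e^{T/24}e^{-L^2T/32}\le e^{-T}.
\end{equation}

\section{The lower bound: main steps of the proof}\label{sec:lower}

\subsubsection*{Subsolutions of the nonlinear problem}

The three lemmas below are stated in the original frame and are proved in Section~\ref{sec:sub}. The first says that the solution of a linear Dirichlet problem is a subsolution as long as it remains small.

\begin{lem}\label{comp}
Let $D$ be closed, $0\le s<s'$ and $0\le\phi\le u(s,\cdot)$. Let $b\in\R$ and $M>0$ be such that $g(z)\ge bz$ on $[0,M]$. If $\underline u(t,y)=e^{b(t-s)}Z^D(s,\phi;t,y)$ is at most $M$ almost everywhere in $(s,s')\times\R$, then $u\ge\underline u$ in $(s,s']\times\R$.
\end{lem}

The second carries a lower bound along a segment of velocity $w$. The solution gains the linear rate $\rho-w^2/2$ until it saturates.

\begin{lem}\label{move}
Let $R$ be large enough, and let $s\ge0$, $x\in\R$, $a\ge0$ and $|w|\le\lambda+1$. Let $E\subset[x,x+1]$ be an $\F_s$-measurable set on which $u(s,\cdot)\ge e^{-a}$. There is a random function $\psi$ on $[0,1]$, determined by $E$ and the noise in $\{s\le t\le s+R,\ |y-x-w(t-s)|\le R^{1/4}\}$, such that
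\[
u(s+R,x+wR+y)\ge\psi(y)\quad\hbox{for }y\in[0,1].
\]
For each $y\in[0,1]$, on the event $|E|\ge1/R$,
\[
\Pm\Big(\log\psi(y)\ge\min\big\{0,(\rho-w^2/2)R-a\big\}-R^{9/10}\ \Big|\ \F_s\Big)\ge1-\frac1R.
\]
\end{lem}

The third brings the solution from the level $e^{-a}$ to a fixed level in a time of order $a$.

\begin{lem}\label{sat}
For each $\theta>0$ there are $p(\theta)>0$ and, for large $a$, deterministic times $t_a=O(a)$ with the following property. Let $E\subset[x,x+1]$ be an $\F_s$-measurable set on which $u(s,\cdot)\ge e^{-a}$. There is an event, determined by $E$ and the noise in $[s,s+t_a]\times[x-\sqrt a,x+\sqrt a]$, on which $u(s+t_a,x)\ge\theta$. Its conditional probability given $\F_s$ is at least $p(\theta)$ when $|E|\ge1/2$. Moreover, $p(\theta)\to1$ as $\theta\to0$.
\end{lem}

\subsubsection*{A lower bound ahead of the front}

\begin{prop}\label{ahead}
Let $S=S(T)\le T-\tau$ and $h=h(T)$ be deterministic, with $S/T\to1$ and $(T/2)^{-1/3}h\to\eta$. Then, uniformly for $y\in[vT+L+1,vT+L+2]$,
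\[
\Pm\big(U(S,y)\ge e^h\big)\ge1-F_\beta(\eta)-o(1).
\]
\end{prop}

\noindent{\bf Proof.} Let $D=\{y\ge vt+L\}$ in the moving frame, $s\in\{0,\tau\}$, and $0\le\phi\le\min(1,U(s,\cdot))$. By Lemma~\ref{up}, w.h.p.,
\[
e^{-\lambda(y-vt)}\Z^D(s,\phi;t,y)\le e^{-\lambda L/2}\quad\hbox{for all }s<t\le T,\ y\in\R.
\]
By (\ref{g}), we may apply Lemma~\ref{comp} with $M=e^{-\lambda L/2}$ and $b=\rho-1/T$. Returning to the moving frame, we obtain w.h.p.
\begin{equation}\label{sub}
U(S,\cdot)\ge e^{-1}\Z^D(s,\phi;S,\cdot).
\end{equation}
Now let $y$ be as in the statement. In each case we show that $U(S,y)\ge e^{-Cm}G$ w.h.p., where $G$ has the law of $G_\beta(T')$ for some $T'\sim T$. Proposition~\ref{laws} then gives the result.

\emph{The case $\beta=2$.} We have $U_0\ge C^{-1}$ on $[L,+\infty)$, so we take $s=0$ and $\phi=C^{-1}\one_{[L,+\infty)}$. By (\ref{sub}) and (\ref{S1}), the claim holds with $G=\partial\Z^D(0,\one;S)$.

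\emph{The case $\beta=4$.} The datum $u_0$ is bounded below on a subinterval of some $[x_0,x_0+1]$. For $x\in[L,2L]$, apply Lemma~\ref{move} from $(0,x_0)$, with $R=\tau$ and $w=\lambda+(x-x_0)/\tau$. Since $\rho=\lambda^2/2$, we have $(\rho-w^2/2)\tau=-\lambda x+O(m)$. Thus, for each such $x$, $U(\tau,x)\ge e^{-Cm}$ w.h.p.

Take $s=\tau$ and $\phi=\min(1,U(\tau,\cdot))$ in (\ref{sub}). The measure $\one_{[L,2L]}(x)\Z^D(\tau,x;S,y)\,dx$ is independent of $\F_\tau$, so averaging gives w.h.p.
\[
U(S,y)\ge e^{-Cm}\Z^D(\tau,\one_{[L,2L]};S,y).
\]
Let $\chi=\phi_4(\cdot-L)$ and $G=\partial\Z^D(\tau,\chi;S)$, which has the law of $G_4(S-\tau)$. W.h.p.\ we have $\chi\le T\one_{[L,2L]}+e^{-L/2}$. Hence, by (\ref{S1}) and Lemma~\ref{up}, w.h.p.,
\[
T^{-3}G\le\Z^D(\tau,\chi;S,y)\le T\,\Z^D(\tau,\one_{[L,2L]};S,y)+e^{-L/3}.
\]
By Proposition~\ref{laws}, $T^{-3}G\ge2e^{-L/3}$ w.h.p., and the claim follows.

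\emph{The case $\beta=1$.} As for $\beta=2$, we have $U(S,y)\ge C^{-1}\Z^D(0,\one;S,y)$ w.h.p. Let $G=\Z(0,\one;S,y)$. It suffices to show that $G-\Z^D(0,\one;S,y)\le e^{-L}$ w.h.p.

A path that leaves $D$ either belongs to $\mathcal O$, or satisfies $\gamma(s_j)\le vs_j+2L$ for some $j<n$. The first contribution is controlled by (\ref{osc}). By Lemma~\ref{up}, that of the index $j$ is
\[
\int_{-\infty}^{vs_j+2L}\Z(0,\one;s_j,x)\,\Z(s_j,x;S,y)\,dx
\le Ce^{T^{1/3+\eps}}e^{-v(y-vs_j-2L)}\int_\R e^{v(y-x)}\Z(s_j,x;S,y)\,dx,
\]
with the convention $\Z(0,\one;0,x)=1$. By (\ref{shear}), the last integral has the law of
\[
e^{v^2(S-s_j)/2}Z(0,\one;S-s_j,0).
\]
Using Lemma~\ref{up} again, we bound the $j$-th contribution, with overwhelming probability, by
\[
C\exp\big(2T^{1/3+\eps}-v(y-vS-2L)\big)\le e^{-v^2\tau/2},
\]
since $y-vS\ge v\tau$. As $\tau\gg L$, a sum over the $n$ indices finishes the proof.\qed

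\subsubsection*{From the bound ahead of the front to the level sets}

Fix $\theta>0$, $\eta\in\R$ and an integer $N\ge1$. Let $t_*$ be the time $t_a$ of Lemma~\ref{sat} for $a=m\log T$, and note that $t_*=o(T^{1/3})$. Set
\[
S=T-t_*-\tau,\qquad h=\eta(T/2)^{1/3}+\lambda ct_*,\qquad y_*=vT+L+1.
\]
Let $E=\{y\in[y_*,y_*+1]:\ U(S,y)\ge e^h\}$. Proposition~\ref{ahead} gives
\[
\Pm(|E|\ge1/\tau)\ge\E|E|-1/\tau\ge1-F_\beta(\eta)-o(1).
\]
On the set $E+\lambda S$ we have $u(S,\cdot)\ge e^{-a}$, where $a=\lambda(y_*+1-vS)-h\ge0$.

For $0\le j<N$, apply Lemma~\ref{move} with $R=\tau$, from the point $y_*+\lambda S$ to the point $x_j=x_\eta(T)+jm$. The velocity is $w=\lambda+d_j/\tau$, where
\[
d_j=v(S+\tau)-y_*+h/\lambda+jm=O(L).
\]
Therefore,
\[
(\rho-w^2/2)\tau-a=\lambda v\tau-\lambda d_j-\frac{d_j^2}{2\tau}-a=-\lambda jm-\lambda-\frac{d_j^2}{2\tau}=O(m).
\]
By averaging, on the event $|E|\ge1/\tau$ we have w.h.p.\ that $u(T-t_*,\cdot)\ge e^{-m\log T}$ on at least half of each interval $[x_j,x_j+1]$.

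Now apply Lemma~\ref{sat} at these $N$ points. The corresponding boxes are disjoint, so the $N$ events are independent given $\F_{T-t_*}$. We conclude that
\begin{equation}\label{lower}
\liminf_{T\to+\infty}\Pm\big(u(T,x_j)\ge\theta\hbox{ for some }j<N\big)\ge\big(1-F_\beta(\eta)\big)\big(1-(1-p(\theta))^N\big).
\end{equation}
Letting $N\to+\infty$, we get
\begin{equation}\label{lower2}
\liminf_{T\to+\infty}\Pm\big(X_\theta(T)\ge x_\eta(T)\big)\ge1-F_\beta(\eta).
\end{equation}

\section{The upper bound: main steps of the proof}\label{sec:upper}

In this section, $S=T-1$ and $J=[vT-2L,vT+2L]$. When $\beta\in\{2,4\}$, the wall is now placed behind the front: $D=\{y\ge-4L\}$. We compare $U$ with a linear solution that runs for a slightly longer time. Define $H$ by
\[
e^{H}=\left\{\begin{array}{ll}
\Z(0,\one;S+\tau,vT)&\hbox{if }\beta=1,\\[2pt]
\partial\Z^D(0,\one;S+\tau+\delta)&\hbox{if }\beta=2,\\[2pt]
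\partial\Z^D(-\tau,\phi_4(\cdot+4L);S+\tau+\delta)&\hbox{if }\beta=4.
\end{array}\right.
\]
By Proposition~\ref{laws}, $(T/2)^{-1/3}H$ converges in law to $F_\beta$. In particular, for any fixed $\kappa>0$, we have $e^{-\kappa L}\le e^H$ w.h.p.

\subsubsection*{The Dirichlet problem behind the front}

\begin{prop}\label{mass}
W.h.p., $\displaystyle\int_JU(S,y)\,dy\le e^{H+Cm}$.
\end{prop}

\noindent{\bf Proof.} Let first $\beta=1$. For each $y\in J$, (\ref{tube2}) gives $\Z(S,y;S+\tau,vT)\ge e^{-3m}$ w.h.p. By averaging, $e^H\ge e^{-4m}\Z(0,\one;S,\one_J)$ w.h.p., and we conclude by (\ref{lin}).

Let now $\beta\in\{2,4\}$, so that $v=0$. A path that leaves $D$ either belongs to $\mathcal O$, or satisfies $\gamma(s_j)\le-3L$ for some $j<n$. In the second case, we use the Markov property at the time $s_j$ in (\ref{FK}), keeping the absorption before $s_j$ and dropping it afterwards. For all other paths we drop it altogether. This gives
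\begin{eqnarray*}
\int_JU(S,y)\,dy&\le&\Z^D(0,U_0;S,\one_J)+C\Z(0,\one;S,\one_J\,|\mathcal O)\\
&&+\sum_{j<n}\int_{-\infty}^{-3L}U(s_j,x)\,\Z(s_j,x;S,\one)\,dx.
\end{eqnarray*}
The second term is controlled by (\ref{osc}). By Lemma~\ref{up} and time reversal, w.h.p.,
\[
\Z(s_j,x;S,\one)\le\exp(T^{1/3+\eps}+|x|/T)\quad\hbox{for all $j$ and $x$}.
\]
On the other hand, (\ref{mean}) gives $\E U(s_j,x)\le CTe^{\lambda x}$. This is the only place where the saturation of $f$ is used. Markov's inequality now shows that w.h.p.
\begin{equation}\label{wall}
\int_JU(S,y)\,dy\le\Z^D(0,U_0;S,\one_J)+e^{-\lambda L}.
\end{equation}

It remains to connect the ends of the paths to the wall. Let $J'=[-4L+\ell,-4L+\ell+1]$. For each $y\in J$ and $y'\in J'$, (\ref{tube2}) gives w.h.p.
\begin{equation}\label{connect}
\Z^D(S,y;S+\tau,y')\ge e^{-Cm},\qquad \Z^D(-\tau,y';0,y)\ge e^{-Cm}.
\end{equation}
Let $(s,\chi)$ be the initial time and datum in the definition of $H$. By (\ref{S2}), the first bound in (\ref{connect}) and averaging, w.h.p.,
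\begin{equation}\label{end}
e^H\ge e^{-m}\Z^D(s,\chi;S+\tau,\one_{J'})\ge e^{-Cm}\Z^D(s,\chi;S,\one_J).
\end{equation}
If $\beta=2$, then $(s,\chi)=(0,\one)$ and $U_0\le C$, so (\ref{wall}) and (\ref{end}) give the result.

If $\beta=4$, then w.h.p.\ $\chi\ge e^{-2\ell}$ on $J'$. We average the second bound in (\ref{connect}) against the measure $\Z^D(0,y;S,\one_J)\,dy\,dy'$ on $J\times J'$, and obtain w.h.p.
\[
\Z^D(-\tau,\chi;S,\one_J)\ge e^{-Cm}\Z^D(0,\one_J;S,\one_J).
\]
Finally, $U_0\le C\one_J+Ce^{-2\kappa L}$ with $\kappa=\nu-\lambda>0$. By Lemma~\ref{up}, w.h.p.,
\begin{equation}\label{steep}
\Z^D(0,U_0;S,\one_J)\le C\Z^D(0,\one_J;S,\one_J)+e^{-\kappa L}.
\end{equation}
Together with (\ref{wall}) and (\ref{end}), this proves the proposition.\qed

\subsubsection*{End of the proof of Theorem~\ref{main}}

We claim that w.h.p.
\begin{equation}\label{upper}
\lambda\big(X_\theta(T)-cT\big)\le H+Cm.
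\end{equation}
Since $H\ge-\lambda L$ w.h.p., we may assume that $X_\theta(T)-cT\ge-L$. At the point $y=X_\theta(T)-\lambda T$ we have $y-vT=X_\theta(T)-cT$ and
\[
U(T,y)\ge\theta e^{\lambda(y-vT)}.
\]
By (\ref{lin}) and Lemma~\ref{up}, this forces $y-vT\le L$ w.h.p.

Next, (\ref{lin}) and (\ref{sup}) give
\[
\E\Big[\sup_{|y-vT|\le L}U(T,y)\ \Big|\ \F_S\Big]\le C\int_\R e^{-(|x-vT|-L)_+}\,U(S,x)\,dx.
\]
By Lemma~\ref{up}, the integral over the complement of $J$ is w.h.p.\ at most $e^{-L/2}$. The integral over $J$ is bounded in Proposition~\ref{mass}. By Markov's inequality, the supremum is w.h.p.\ at most $Te^{H+Cm}$, and (\ref{upper}) follows.

Since $m=o(T^{1/3})$ and $F_\beta$ is continuous, (\ref{upper}) implies
\[
\limsup_{T\to+\infty}\Pm\big(X_\theta(T)\ge x_\eta(T)\big)\le1-F_\beta(\eta).
\]
With (\ref{lower2}), this proves (\ref{law}). It also gives the upper bound in (\ref{profile}). The lower bound in (\ref{profile}) is (\ref{lower}) with $N=1$, because $p(\theta)\to1$ as $\theta\to0$.\qed

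\section{Proof of Lemmas~\ref{up} and~\ref{tube}}\label{sec:est}

\subsubsection*{Proof of Lemma~\ref{up}}

For integers $i,j$ and $1\le k\le R$, let $I_j=[j,j+1]$ and $Y_{ijk}=Z(0,\one_{I_i};k,\one_{I_j})$. We have
\[
Z(-1,i;k+1,j)\ge Y_{ijk}\,\min_{x\in I_i}Z(-1,i;0,x)\,\min_{y\in I_j}Z(k,y;k+1,j).
\]
The product of the two minima is positive and independent of $Y_{ijk}$, and its law does not depend on $i,j,k$. Hence it exceeds a constant $e^{-C}$ with probability at least $1/2$. By (\ref{shear}),
\[
\Pm(Y_{ijk}>e^a)\le2\,\Pm\Big(\log Z(0,0;k+2,0)>a-C+\frac{(i-j)^2}{2(k+2)}\Big).
\]
Choose
\[
a=\frac12R^{1/3+\eps}+\frac{|j|}{2R}-\frac{(i-j)^2}{4(R+2)}.
\]
By (\ref{tails}), the sum of these probabilities over $i,j,k$ is at most $R^C\exp(-R^\eps/4)$ for large $R$. Summing the bounds $Y_{ijk}\le e^a$, we find that with overwhelming probability, for all $k$,
\[
W_k:=\int_\R e^{-|y|/R}Z(0,\one;k,y)\,dy\le CR^{3/2}\exp\big(\tfrac12R^{1/3+\eps}\big).
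\]
On the other hand, (\ref{sup}) gives
\[
\E\Big[\sup_{k+1\le t\le k+2,\ y\in\R}e^{-|y|/R}Z(0,\one;t,y)\ \Big|\ \F_k\Big]\le CW_k,
\]
and the same supremum over $0<t\le2$ has mean at most $CR$. We conclude by Markov's inequality and a union bound over $k$.\qed

\subsubsection*{Proof of Lemma~\ref{tube}}

Let $l=R^{1/4}$, and divide $[0,R]$ into $k=\lceil R^{3/4}\rceil$ intervals of length $l'\in[l/2,l]$. For $x,y\in[0,1]$, (\ref{shear}) and (\ref{tails}) give $Z(0,x;l',y)\ge2\exp(-l^{2/5})$ with overwhelming probability. By (\ref{chaos}) and the reflection principle for the Brownian bridge,
\[
\E\,(Z-Z^D)(0,x;l',y)\le2\exp\Big(\frac l{24}-\frac{2(l-1)^2}{l}\Big)\le e^{-l}.
\]
Hence $Z^D(0,x;l',y)\ge\exp(-l^{2/5})$ with overwhelming probability.

Set $x_0=x$ and $x_k=y$. For each $(x_1,\dots,x_{k-1})\in[0,1]^{k-1}$, a union bound gives, with overwhelming probability,
\[
\prod_{i=0}^{k-1}Z^D(il',x_i;(i+1)l',x_{i+1})\ge\exp(-kl^{2/5})\ge\exp(-2R^{17/20}).
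\]
The integral of this product over $[0,1]^{k-1}$ is at most $Z^D(0,x;R,y)$. As $17/20<7/8$, averaging finishes the proof.\qed

\section{Proof of Lemmas~\ref{comp}, \ref{move} and~\ref{sat}}\label{sec:sub}

\subsubsection*{Proof of Lemma~\ref{comp}}

The argument is pathwise. Choose $k\ge|b|$ so that $g(z)+kz$ is non-decreasing on an interval containing $[0,M]$ and the values of $u$ on $[s,s']\times\R$. Then $g(u)+ku\ge(b+k)\min(u,M)\ge0$. Since $Z\ge Z^D$, (\ref{duh}) gives
\[
u(t,y)\ge e^{-k(t-s)}Z^D(s,\phi;t,y)+(b+k)\int_s^te^{-k(t-t')}Z^D\big(t',\min(u(t'),M);t,y\big)\,dt'.
\]
The function $\underline u$ satisfies the corresponding equality, with $\underline u(t')$ in place of the minimum. Let $d=(\underline u-u)_+$. As $\underline u\le M$, we have $\underline u-\min(u,M)\le d$ almost everywhere, and so
\[
d(t,y)\le(b+k)\int_s^tZ^D(t',d(t');t,y)\,dt'.
\]
Start from $d\le CZ^D(s,\phi;\cdot,\cdot)$ and iterate $j$ times. The Chapman--Kolmogorov identity gives
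\[
d(t,y)\le C\,\frac{[(b+k)(t-s)]^j}{j!}\,Z^D(s,\phi;t,y).
\]
Hence $d=0$.\qed

\subsubsection*{Proof of Lemma~\ref{move}}

Condition on $\F_s$ and move $(s,x)$ to the origin. Let
\[
\omega=\rho-w^2/2,\qquad a'=\max(a,\omega R)+R^{1/2},
\]
and let $D=\{|y-wt|\le R^{1/4}\}$ and $D_0=\{|y|\le R^{1/4}\}$. Define $z(t,y)=e^{\rho t-a'}Z^D(0,\one_E;t,y)$. By (\ref{shear}),
\[
z(t,wt+y)=e^{\omega t-a'}\int_Ee^{-w(y-x)}Z_w^{D_0}(0,x;t,y)\,dx.
\]
Since $a\ge0$, we have $\omega t-a'\le-R^{1/2}$ for $0\le t\le R$.

Let $A$ be the event that $z\le M:=\exp(-R^{1/2}/2)$ almost everywhere in $(0,R)\times\R$. It is determined by $E$ and the noise in $D$, and it is overwhelming by Lemma~\ref{up}. On $A$, Lemma~\ref{comp} applies with $b=\rho-1/R$ and gives $u\ge e^{-1}z$. We may thus take
\[
\psi(y)=e^{-1}\one_A\,z(R,wR+y).
\]
If $|E|\ge1/R$ and $y\in[0,1]$, Lemma~\ref{tube} and averaging over $E$ give, with overwhelming probability,
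\[
z(R,wR+y)\ge\frac1{2R}\exp\big(\omega R-a'-|w|-R^{7/8}\big).
\]
Since $\omega R-a'=\min(0,\omega R-a)-R^{1/2}$, the lemma follows.\qed

\subsubsection*{Proof of Lemma~\ref{sat}}

Assume first that $a_0=\log(1/\theta)$ is large. Let $a_j=2^ja_0$ and $R_j=a_j/\rho$, so that $R_j^{9/10}\le a_j/2$. Let $k$ be the first index with $a_k\ge a$, and put $E_k=E$.

For $j=k,\dots,1$, apply Lemma~\ref{move} to the set $E_j$, with $w=0$, the level $e^{-a_j}$ and the duration $R_j$. Call $\psi_j$ the resulting function, and let
\[
E_{j-1}=x+\{y\in[0,1]:\ \psi_j(y)\ge e^{-a_{j-1}}\}.
\]
If $|E_j|\ge1/2$, averaging shows that $|E_{j-1}|\ge1/2$ with conditional probability at least $1-2/R_j$. In the last step, we also have $\psi_1(0)\ge e^{-a_0}$ with conditional probability at least $1-1/R_1$. The total duration is at most $4a/\rho$, and for large $a$ only the noise within distance $\sqrt a$ of $x$ is used. This proves the lemma for small $\theta$, with $p(\theta)=1-3\rho/a_0$.

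For the remaining values of $\theta$, we run this construction with a fixed large $a_0$ and add one step. Move its endpoint to the origin, so that $u(0,\cdot)\ge e^{-a_0}$ on a set $E_0\subset[0,1]$ with $|E_0|\ge1/2$. Fix a large $R$, and let
\[
D=[0,R]\times[-R^{1/4},R^{1/4}],\qquad z(t,y)=e^{-a_0}Z^D(0,\one_{E_0};t,y).
\]
By Lemmas~\ref{up} and~\ref{tube} and averaging, there is a constant $A\ge1/\theta$, independent of $E_0$, such that $z\le A$ and $z(R,0)\ge1/A$ with probability at least $1/2$.

Choose $b$ with $g(\zeta)\ge b\zeta$ on $[0,A^2\theta]$, and then $h$ with $e^{(b+h)R}=A\theta$. Adding $h\one_D$ to the noise multiplies $z(t,\cdot)$ by $e^{ht}$. Hence, for the shifted noise, the event
\[
\big\{e^{bt}z\le A^2\theta\hbox{ a.e. in }D,\quad e^{bR}z(R,0)\ge\theta\big\}
\]
has probability at least $1/2$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, its probability for the original noise is at least $\frac14e^{-h^2|D|}$. On this event, Lemma~\ref{comp} gives $u(R,0)\ge\theta$.\qed

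\section{Proof of Lemma~\ref{bdry} and Proposition~\ref{laws}}\label{sec:laws}

\subsubsection*{Proof of Lemma~\ref{bdry}}

Take $s=0$, and assume that $\phi$ does not vanish almost everywhere on $(0,+\infty)$. By (\ref{chaos}), the chaos kernels of $Z^+(0,\phi;t,y)/\E Z^+(0,\phi;t,y)$ are the joint densities $\pi_k^y$ of a mixture of Brownian bridges conditioned to stay positive. We claim that, with $t_0=0$ and $t_{k+1}=t$,
\begin{equation}\label{dens}
\pi_k^y\le C^k\,t^{1/2}\prod_{i=0}^k(t_{i+1}-t_i)^{-1/2}.
\end{equation}

By the Markov property, it suffices to bound the probability density
\[
\pi(z)=\frac{p_s^+(x,z)\,p^+_{s'}(z,y)}{p^+_{s+s'}(x,y)},\qquad z>0,
\]
by $C/\varsigma$, where $\varsigma^2=ss'/(s+s')$. By (\ref{pplus}), $\pi(z)$ is proportional to $e^{-(z-z_0)^2/(2\varsigma^2)}\chi(z)$, where $z_0>0$ and $\chi(z)=(1-e^{-2xz/s})(1-e^{-2yz/s'})$. The function $\chi$ is increasing, while $\chi(z)/z^2$ is decreasing. Hence, for $z>0$ and $z'\in[z_0+\varsigma,z_0+2\varsigma]$,
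\[
\chi(z)\le\chi(z')\max(1,z/z')^2\le\chi(z')\big(1+|z-z_0|/\varsigma\big)^2.
\]
It follows that $\pi(z)\le C\pi(z')$. Integration in $z'$ gives $\pi(z)\le C/\varsigma$, and (\ref{dens}) is proved.

As $\pi_k^y$ has integral one in the space variables, (\ref{dens}) yields
\[
\|\pi_k^y\|_{L^2}^2\le\frac{C^kt^{k/2}}{\Gamma((k+1)/2)}.
\]
Summing over $k\ge1$ gives the variance bound for $y>0$. As $y\downarrow0$, the densities $\pi_k^y$ converge pointwise to probability densities, in which $p^+(\cdot,y)$ is replaced by $\partial_yp^+(\cdot,0)$. By Scheff\'e's lemma, they converge in $L^1(\R^k)$ for fixed times. By (\ref{dens}) and dominated convergence, they converge in $L^2$ in all variables, and so does the whole chaos series. The variance bound passes to the limit.\qed

\subsubsection*{Proof of Proposition~\ref{laws}}

We use the following results, written in our normalization, which includes the factor $e^{t/24}$.
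\begin{itemize}
\item[(a)] (Amir, Corwin and Quastel~\cite{ACQ}.) The variable $(t/2)^{-1/3}\log Z(0,0;t,0)$ converges in law to $F_{\rm GUE}$.

\item[(b)] (Quastel and Sarkar~\cite{QS}, Vir\'ag~\cite{Vi}, Wu~\cite{Wu}.) The KPZ equation converges to the KPZ fixed point. For flat data, this gives that $(t/2)^{-1/3}\log Z(0,\one;t,0)$ converges in law to $F_{\rm GOE}(2^{2/3}\,\cdot)$.

\item[(c)] (Imamura, Mucciconi and Sasamoto~\cite{IMS}.) Let $z_A$ solve $z_t=\frac12z_{yy}+(\frac1{24}+\xi)z$ for $y>0$, with $z_y(t,0)=Az(t,0)$ and $z(0,\cdot)=\delta_0$. If $A>-1/2$, then $(t/2)^{-1/3}\log z_A(t,0)$ converges in law to $F_{\rm GSE}$.

\item[(d)] (Parekh~\cite{Pa}.) For each $t>0$ and $A\in\R$, the variable $z_A(t,0)$ has the law of $\partial Z^+(0,\phi;t)$ with $\phi(x)=e^{B(x)-(A+1/2)x}$. A different convention for the boundary mass $\delta_0$ would only change a constant factor.

\item[(e)] (Barraquand and Wang~\cite{BW}, with all parameters equal.) Let $W_{j,x}$ be independent inverse gamma variables with the same shape parameter, and let $N$ be odd. Give a simple random walk path $(\omega_0,\dots,\omega_N)$, with $\omega_0=0$, the weight $\prod_{j=0}^NW_{j,\omega_j}$. The total weight of the paths with $\omega_N=1$ has the same law as the total weight of the non-negative paths with a free endpoint.
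\end{itemize}

The case $\beta=1$ is (b). The case $\beta=4$ follows from (c) and (d) with $A=1/2$. The case $\beta=2$ follows from (a) and the identity in law
\begin{equation}\label{ident}
\partial Z^+(0,\one;t)\ \stackrel{d}{=}\ 2Z(0,0;t,0).
\end{equation}
Continuum identities of this kind were obtained by Barraquand and Le Doussal~\cite{BLD}. For completeness, we derive (\ref{ident}) from (e) by the intermediate disorder limit of Alberts, Khanin and Quastel~\cite{AKQ}, which was adapted to positive walks in~\cite{Pa}.

Both sides of (\ref{ident}) have the mean $2e^{t/24}p_t(0)$. After division by the mean and a time reversal, their chaos kernels are the joint densities of the Brownian meander and of the Brownian bridge on $[0,t]$, respectively.

In (e), choose the shape parameter $2+2\sqrt{N/t}$. Then $\zeta=W/\E W-1$ has the variance $\frac12\sqrt{t/N}$, and $\E\zeta^4\le C(\E\zeta^2)^2$. Divided by its mean, each total weight is the average of $\prod_j(1+\zeta_{j,\omega_j})$ over the corresponding paths. Expanding the product gives a polynomial chaos whose coefficients are the joint laws of the conditioned walk. Rescale time by $t/N$ and space by $\sqrt{t/N}$. The variance of $\zeta$ then corresponds to a white noise of unit strength. By~\cite[Theorem~2.3]{CSZ}, the polynomial chaos converges in law to the Wiener chaos, provided that each rescaled kernel converges in $L^2$ and the series of their squared norms has uniformly small tails.

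The kernels converge pointwise, by the reflection principle and the local limit theorem. As in the proof of Lemma~\ref{bdry}, both conditions then follow from the discrete analog of (\ref{dens}). For the bridge, this is a consequence of Stirling's formula.

For the positive walk, let $q_j(x,y)$ be the transition kernel of the walk killed at $-1$, and let $h_j(x)=\sum_yq_j(x,y)$. The reflection principle gives the classical bounds
\[
h_j(x)\asymp\min\Big(1,\frac{x+1}{\sqrt{j+1}}\Big),\qquad q_j(x,y)\le Cj^{-1/2}h_j(x)\,e^{-(x-y)^2/(Cj)}.
\]
If $M$ steps remain, the conditioned walk goes from $x$ to $y$ in $j$ steps with probability
\[
q_j(x,y)\,h_{M-j}(y)/h_M(x).
\]
For $j\ge M/2$, we have $h_j(x)\le Ch_M(x)$. For $j\le M/2$, we have
\[
h_j(x)\,\frac{h_{M-j}(y)}{h_M(x)}\le Ch_j(x)\Big(1+\frac{|x-y|}{x+1}\Big)\le C\Big(1+\frac{|x-y|}{\sqrt j}\Big).
\]
In both cases the transition probability is at most $Cj^{-1/2}$, which gives the discrete form of (\ref{dens}). Letting $N\to+\infty$ in (e) proves (\ref{ident}).\qed

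\section{Proof of Theorem~\ref{delay}}\label{sec:delay}

(i) Let
\[
A_T=(T/2)^{-1/3}\lambda\big(X_\theta(T)-cT\big),\qquad A'_T=(T/2)^{-1/3}(H+Cm).
\]
By (\ref{upper}), $A_T\le A_T'$ w.h.p. Both variables converge in law to $F_\beta$, so $\E[\arctan A'_T-\arctan A_T]\to0$. It follows that $\arctan A'_T-\arctan A_T\to0$ in probability, and by tightness $A_T'-A_T\to0$ in probability. The variable $H$ depends only on $\xi$, $B$, $r$, $\lambda$ and $\beta$. We may thus use the same $H$ for the two fronts, and (i) follows.

(ii) Let $\bar u$ solve the linearized equation. In the moving frame, it becomes $\bar U(t,y)=\Z(0,U_0;t,y)$. Let $S$ and $J$ be as in Section~\ref{sec:upper}, and put $\bar H=\log\Z(-\tau,0;S+\tau,0)$. Using (\ref{tube2}) and averaging at both ends, we get w.h.p.
\[
e^{\bar H}\ge e^{-Cm}\Z(0,\one_J;S,\one_J).
\]
The bound (\ref{steep}) also holds without the wall, so $\int_J\bar U(S,y)\,dy\le e^{\bar H+Cm}$ w.h.p. The derivation of (\ref{upper}) from Proposition~\ref{mass} used no property of $U$ other than (\ref{lin}). Hence $\lambda(\bar X_\theta(T)-cT)\le\bar H+Cm$ w.h.p., and (a) gives
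\[
\limsup_{T\to+\infty}\Pm\big(\bar X_\theta(T)\ge x_\eta(T)\big)\le1-F_{\rm GUE}(\eta).
\]

Conversely, let $y=x_\eta(T)-cT$, and let $E$ be a bounded interval on which $U_0\ge C^{-1}$. By (\ref{shear}) and (a),
\[
\Pm\big(\Z(0,x;T,y)\ge T^2e^{\lambda y}\big)\to1-F_{\rm GUE}(\eta)\quad\hbox{uniformly for }x\in E.
\]
Therefore, with probability at least $1-F_{\rm GUE}(\eta)-o(1)$, the set of $x\in E$ for which this inequality holds has measure at least $1/T$. On that event,
\[
\bar u(T,x_\eta(T))=e^{-\lambda y}\,\bar U(T,y)\ge C^{-1}T\ge\theta.
\]
This proves the GUE limit for $\bar X_\theta$.

Finally, $u\le\bar u$, so the delay is non-negative. The pair of rescaled fronts is tight, and each of its limit laws has the marginals $F_{\rm GUE}$ and $F_{\rm GSE}$. Their means are approximately $-1.771$ and $-3.262$, which gives the last assertion.\qed

\end{document}
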